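\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\overline\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Analyticity on special domains]{Analyticity on domains defined by sums of squares of holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tartakoff and Treves proved that Kohn's solution of the $\db$ equation is real analytic up to a strictly pseudoconvex, real analytic boundary wherever the datum is. At weakly pseudoconvex points, Derridj and Tartakoff obtained the same conclusion for several families of models. Here we treat all the special domains
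\[
\Im w>|f_1(z)|^2+\dots+|f_l(z)|^2,\qquad (z,w)\in\C^{n-1}\times\C,
\]
with arbitrary holomorphic $f_j$ and in any dimension. We prove that local analyticity holds near a boundary point if and only if the point has finite type. More generally, it holds on preimages of strictly pseudoconvex domains under finite holomorphic maps, subject to a generic transversality condition. On these domains the Bergman projection preserves local analyticity, and the Bergman kernel is analytic off the boundary diagonal. The proof uses a quasiconformal deformation of the diagonal, adapted to a Lipschitz stratification of the image of the map.
\end{abstract}
\maketitle

\section{Introduction and statement of theorems}

In \cite{K05}, Kohn found a sum of squares of complex vector fields on the Heisenberg group which is hypoelliptic in spite of a large loss of derivatives. In an appendix to that paper, Derridj and Tartakoff showed it to be analytic hypoelliptic. Tartakoff \cite{T06} then replaced the Heisenberg vector field by
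\[
L=\frac{\partial}{\partial z}+i\bar z|z|^{2m}\frac{\partial}{\partial t},
\]
which belongs to the weakly pseudoconvex hypersurface $\Im w=|z^{m+1}|^2/(m+1)$.

Behind this work lies an older question: at which weakly pseudoconvex points does the analyticity theorem of Tartakoff \cite{T78,T80} and Treves \cite{Tr78} survive? Finite type is enough for $C^\infty$ regularity \cite{K79,DF78}. It is not enough for analyticity, as Christ and Geller \cite{CG} showed for $\db_b$ on $\Im w=(\Re z)^4$. The positive results known to us need a particular structure. They concern radial models \cite{DT88}, certain models without maximal estimates \cite{DT91}, completely decoupled domains \cite{DT93}, and classes of rigid hypersurfaces in $\C^2$ \cite{DT95}.

The hypersurface of \cite{T06} bounds the simplest of the \emph{special domains} of Kohn \cite{K79} and Siu \cite{Siu},
\begin{equation}\label{special}
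\Im w>|f(z)|^2,\qquad (z,w)\in\C^{n-1}\times\C,
\end{equation}
where $f=(f_1,\dots,f_l)$ is holomorphic. A boundary point $(z,w)$ has finite type exactly when $z$ is isolated in its fiber of $f$. The Levi form degenerates over the critical set of $f$, which may be singular and of positive dimension, and its eigenvalues need not be comparable. We answer the question for this entire class.

Write $A^2(\Omega)$ for the Bergman space of $\Omega$ and $\Pi_\Omega$ for the Bergman projection. A function or form on $\Omega$ is \emph{analytic at} $p\in\partial\Omega$ if near $p$ it is the restriction of one that is real analytic in a full neighborhood of $p$.

\begin{definition}
$\Omega$ is \emph{analytically regular at $p$} if every $u\in L^2(\Omega)$ which is orthogonal to $A^2(\Omega)$, and for which $\db u$ is analytic at $p$, is itself analytic at $p$.
\end{definition}

This says that Kohn's solution of $\db u=\alpha$, for a $(0,1)$-form $\alpha$, is analytic at $p$ when $\alpha$ is. Taking $u=\phi-\Pi_\Omega\phi$ shows that $\Pi_\Omega$ then preserves analyticity at $p$. In the theorems below no regularity of $\partial\Omega$ is required away from the points named.

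\begin{theorem}\label{thm1}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain which, in some holomorphic coordinates near $p\in\partial\Omega$, has the form \eqref{special}. Then $\Omega$ is analytically regular at every boundary point in a neighborhood of $p$ if and only if $p$ has finite type.
\end{theorem}

The positive half is a case of a theorem which needs no symmetry. A holomorphic germ at $p_0$ is \emph{finite} if $p_0$ is isolated in its fiber.

\begin{theorem}\label{thm2}
Let $F:(\C^n,p_0)\to\C^N$ be a finite holomorphic germ. There are a neighborhood $U$ of $p_0$ and a finite partition of $F(U)$ into bounded semianalytic complex manifolds, depending only on $F$, with the following property.

Let $\Omega$ be a bounded pseudoconvex domain which equals $\{\rho\circ F<0\}$ near $p\in U\cap\partial\Omega$, where $\rho$ is real analytic and strictly plurisubharmonic near $F(p)$. Assume that one of the following holds:
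\begin{enumerate}
\item[(a)] $F(p)$ is not a critical point of the restriction of $\rho$ to the manifold of the partition that contains it;
\item[(b)] $F(z,w)=(f(z),w)$ in coordinates near $p$, and $\partial\rho/\partial w\ne0$ at $F(p)$.
\end{enumerate}
Then $\Omega$ is analytically regular at $p$.
\end{theorem}

\begin{theorem}\label{thm3}
Let $p$ be a smooth boundary point of $\Omega$ as in Theorem \ref{thm2}. Let $p'\neq p$ be another such point, or a point of $\Omega$. Then the Bergman kernel $K(x,y)$ extends to a neighborhood of $(p,p')$, holomorphically in $(x,\bar y)$.

In particular, let $F:\C^n\to\C^N$ be proper and holomorphic. For all $c$ outside a discrete set, $\Omega=\{|F|^2<c\}$ is analytically regular at every boundary point, and $K$ is real analytic on $\overline\Omega\times\overline\Omega$ off the boundary diagonal.
\end{theorem}

We record two consequences. The first is phrased in terms of vector fields, as in \cite{T06}. It is the property which fails in \cite{CG}.

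\begin{corollary}\label{cor1}
On $\C^{n-1}\times\mathbb R$ let
\[
L_j=\frac{\partial}{\partial z_j}+i\,\frac{\partial|f|^2}{\partial z_j}\frac{\partial}{\partial t},
\]
where $f$ is finite at $z^0$. Suppose that near $(z^0,t^0)$ we have $u=\sum L_jv_j$ with $v_j\in C^\infty$, and that all $\overline L_ju$ are real analytic. Then $u$ is real analytic near $(z^0,t^0)$.
\end{corollary}

\begin{corollary}\label{cor2}
Let $F:\mathcal X\to\mathbb P^N$ be a finite holomorphic map from a compact complex manifold. Give $\mathcal L=F^*\mathcal O(1)$ the pullback of the Fubini--Study metric, and let $K_j$ be the Bergman kernel of the space of holomorphic top degree forms with values in $\mathcal L^j$. On each compact subset of $\mathcal X\times\mathcal X$ disjoint from the diagonal, $|K_j|\le Ce^{-cj}$ for some $C,c>0$.
\end{corollary}

The curvature here degenerates wherever $F$ ramifies. Rapid off-diagonal decay at ramification points of corank one was obtained recently by Chiang \cite{Ch}.

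The method of \cite{T06} localizes high powers of $\partial/\partial t$ with correction terms fitted to the model. We localize instead the integral that defines $\Pi_\Omega$. It is taken over the diagonal $\{(x,\bar x):x\in\Omega\}$, which we move slightly near $p$, keeping its boundary in the complexification of $\partial\Omega$. The first projection of the new chain contains $p$. Section 2 proves that the deformed pairing stays nondegenerate if the deformation respects the ramification of $F$. Section 3 constructs such a deformation, which is in general only Lipschitz. Section 4 completes the proofs.

Several ideas are borrowed. Proving analyticity by a deformation into the complex domain goes back to Sj\"ostrand \cite{Sj}. In the absence of ramification, inequality \eqref{beur} below is a form of the quasi-isometry of Liu, Rao and Yang \cite{LRY}, which Huang \cite{Hu} extended to the complete metrics of Donnelly--Fefferman \cite{DoF} and Gromov \cite{G}. The stratifications are those of Mostowski \cite{M}.

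\section{The {\it a priori} estimate}

Choose a representative $F:U\to W$ which is proper, with $U$ connected and $W\subset\C^N$ bounded and convex. Then $Y=F(U)$ is an irreducible analytic set of dimension $n$. After shrinking, choose $h$ holomorphic near $\overline W$, with $|h|\le1/2$ and $h|_Y\not\equiv0$, which vanishes on the singular set of $Y$ and on the image of $\{\operatorname{rank}dF<n\}$. We also write $h$ for $h\circ F$, and we put $Z=\{x\in U:h(x)=0\}$. Then
\begin{equation}\label{cover}
F:U\setminus Z\longrightarrow Y\setminus h^{-1}(0)
\end{equation}
is a finite unramified covering of complex manifolds.

One extra coordinate will be useful in Section 3. We therefore regard $\C^N$ as $\{q_{N+1}=0\}\subset\C^{N+1}$ and add $|q_{N+1}|^2$ to $\rho$. Put $a=F(p)$, so that $\rho(a)=0$ and $d\rho(a)\ne0$. Balls denoted by $B,B_0,B_1,B'$ are small and centered at $a$. Fix $B\Subset B_0$, and let $X$ be the component of $F^{-1}(B_0)$ containing $p$. The map $F:X\to B_0$ is proper, $p$ is the only preimage of $a$ in $X$, and $X$ shrinks to $p$ as $B_0$ shrinks.

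We write $\|v\|_{0,1}=\sup|v|+\operatorname{Lip}v$ and $\|G\|_{1,1}=\sup|G|+\|dG\|_{0,1}$. Functions on subsets of $\C^n$ are identified with $(n,0)$-forms. Forms carry their Hodge norms, so that $|\int\alpha\wedge\beta|\le\|\alpha\|\|\beta\|$. For an $(n,0)$-form, $\|g\|^2=|\int g\wedge\bar g|$ in every metric.

Let $\rho(q,\zeta)$ be the holomorphic function with $\rho(q,\bar q)=\rho(q)$. Subscripts $1$ and $2$ denote derivatives in $q$ and $\zeta$. At $(a,\bar a)$ we have the following fact. If $T$ is a complex subspace with $\rho_1|_T\neq0$, and $v\in T$, $b\in\C$, then
\begin{equation}\label{levi}
\rho_2\bar v=0,\quad (b\rho_1+\rho_{12}\bar v)|_T=0\quad\Longrightarrow\quad v=0,\ b=0.
\end{equation}
Indeed the first equation gives $\rho_1v=0$. The second, applied to $v$, then says that the complex Hessian of $\rho$ vanishes on $v$.

\begin{definition}
A \emph{deformation of size $\eps$} is a function $r=\rho+e$, where $e$ is real, vanishes outside $B$, and $\|e\|_{1,1}\le\eps$. Its \emph{polar map} $\kappa=\kappa_r$ is defined, together with a function $\lambda$ close to $1$, by
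\begin{equation}\label{polar}
\rho\big(q,\overline{\kappa(q)}\big)=r(q),\qquad \lambda(q)\,\rho_1\big(q,\overline{\kappa(q)}\big)=\partial r(q).
\end{equation}
A \emph{lift} of $\kappa_r$ is a homeomorphism $k$ of $X\setminus Z$, equal to the identity outside $F^{-1}(B)$, such that
\begin{equation}\label{lift}
F\circ k=\kappa_r\circ F,\qquad |h\circ k-h|\le\tfrac12|h|.
\end{equation}
\end{definition}

By \eqref{levi} with $T=\C^{N+1}$ and the implicit function theorem, \eqref{polar} determines $(\kappa(q),\lambda(q))$ as a smooth function of $(q,e(q),de(q))$. It equals $(q,1)$ when $e(q)$ and $de(q)$ vanish. Extending by these values outside $B$, we get
\begin{equation}\label{small}
\|\kappa_r-\id\|_{0,1}+\|\lambda-1\|_{0,1}\le C\eps,
\end{equation}
with $C$ independent of $B$. So $\kappa_r$ is a bi-Lipschitz homeomorphism of $\C^{N+1}$, and by \eqref{cover} any lift is locally bi-Lipschitz.

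\begin{proposition}\label{apriori}
Let $r$ be a deformation of sufficiently small size $\eps$, and let $k$ be a lift of $\kappa_r$. Put $D=\{x\in X:r(F(x))<0\}$ and $D^*=k(D\setminus Z)$. Then for all $g\in A^2(D^*)$,
\[
\tfrac12\|g\|\le\|\Pi_D(k^*g)^{n,0}\|\le\|(k^*g)^{n,0}\|\le2\|g\|.
\]
\end{proposition}

\begin{proof}
Put $D'=D\setminus Z$ and $\alpha=k^*g$. This form is locally bounded and closed on $D'$. Constants in this proof may depend on $B$ and $B_0$, but not on $r$ or $\eps$.

\emph{Step 1: a metric.} Let $E=\{q\in2\overline B_0:r(q)\ge0\}$. Let $\tilde e$ be the Whitney extension \cite[Ch.~VI]{St} of the $1$-jet of $e$ on $E$. It is smooth off $E$, and $\|\tilde e\|_{1,1}\le C\eps$. On $B_0\cap\{r<0\}$ we have $\dist(\cdot,E)\le C|r|$, because $dr$ is close to $d\rho(a)$. On that set, therefore, $\tilde r=\rho+\tilde e$ is smooth and uniformly strictly plurisubharmonic, and
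\[
|\tilde r-r|\le C\eps r^2,\qquad |d\tilde r-dr|\le C\eps|r|.
\]
With $R_0$ the radius of $B_0$, set
\[
\varphi=-\log(-\tilde r\circ F)-\log(R_0^2-|F-a|^2),\qquad \omega=i\partial\db\varphi.
\]
Then $\varphi$ exhausts $D$, and $\omega$ is a K\"ahler metric on $D'$ with $|d\varphi|_\omega+|dh|_\omega\le C$. Identify tangent vectors to $D'$ with their images under $dF$. Over $B$ we then have
\begin{equation}\label{metric}
|\xi|_\omega^2\asymp\frac1{|r|}\Big(|\xi|^2+\frac{|\partial r(\xi)|^2}{|r|}\Big).
\end{equation}

\emph{Step 2: $k$ is nearly holomorphic for $\omega$.} Let $k$ be differentiable at $x\in D'$, with $q=F(x)\in B$. Let $\Lambda:T_qY\to T_{\kappa(q)}Y$ be the differential of $\kappa|_Y$. By \eqref{small}, $|\Lambda\xi-\xi|\le C\eps|\xi|$.

Consider the complex linear forms $\theta=\partial r(q)$ and $\theta'=\overline{\rho_2}$, where $\rho_2$ is evaluated at $(q,\overline{\kappa(q)})$. Differentiating the first equation of \eqref{polar} along $Y$ and using the second gives
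\[
\lambda^{-1}\theta(\xi)+\overline{\theta'(\Lambda\xi)}=\theta(\xi)+\overline{\theta(\xi)}.
\]
Hence $|\theta'(\Lambda\xi)-\theta(\xi)|\le C\eps|\theta(\xi)|$. So the complex linear maps
\[
\iota\xi=\big(\xi,|r(q)|^{-1/2}\theta(\xi)\big),\qquad \iota'\xi=\big(\xi,|r(q)|^{-1/2}\theta'(\xi)\big)
\]
satisfy $|\iota'\Lambda\xi-\iota\xi|\le C\eps|\iota\xi|$.

Split $\Lambda=\Lambda'+\Lambda''$ into its complex linear and antilinear parts. The last inequality gives $|\iota'\Lambda''\xi|\le C\eps|\iota\xi|$ and $|\iota'\Lambda'\xi|\ge(1-C\eps)|\iota\xi|$. By \eqref{metric}, $\Lambda=\Lambda'(I+\mu)$, where $\mu$ is antilinear and $|\mu|_\omega\le C\eps$. It follows that $\alpha^{n,0}=(\Lambda')^*g$, that $\alpha=(I+\mu)^*\alpha^{n,0}$, and that
\[
k^*(g\wedge\bar g)=\det\nolimits_{\mathbb R}(I+\mu)\;\alpha^{n,0}\wedge\overline{\alpha^{n,0}}.
\]
Outside $F^{-1}(\overline B)$ we have $\alpha=g$. Changing variables, we obtain
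\begin{equation}\label{qc}
\|\alpha^{n,0}\|=(1+O(\eps))\|g\|,\qquad \|\alpha-\alpha^{n,0}\|_\omega\le C\eps\|g\|.
\end{equation}

\emph{Step 3: a primitive.} Let $u=\alpha^{n,0}-\Pi_D\alpha^{n,0}$. We construct an $(n-1,0)$-form $\gamma$ on $D'$ with $\partial\gamma=u$ and
\begin{equation}\label{gamma}
\|\db\gamma\|_\omega\le\|u\|,\qquad \|\gamma\|_\omega\le C\|u\|,\qquad
t\,\Big\||h|^t\frac{dh}h\wedge\gamma\Big\|\le2\|u\|
\end{equation}
for every $t>0$.

The function $\psi=-\log(-\log|h|^2)$ satisfies $\partial\db\psi=\partial\psi\wedge\db\psi$ on $D'$. For $0<\delta\le1$ let $\omega_\delta=i\partial\db(\varphi+\delta\psi)$. This metric is complete on $D'$, since $\varphi-\psi$ is an exhaustion with bounded gradient. The gradient of its potential $\varphi+\delta\psi$ is bounded uniformly in $\delta$.

Let $\beta$ be a test form of type $(n-1,0)$ on $D'$. In the metric $\omega_\delta$ we have
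\begin{equation}\label{three}
\begin{gathered}
\|\db\beta\|^2=\|\partial\beta\|^2+\|\partial^*\beta\|^2,\qquad \|\beta\|\le C\|\db\beta\|,\\
t\,\Big\||h|^t\frac{dh}h\wedge\beta\Big\|\le\|\partial\beta\|+\|\db\beta\|.
\end{gathered}
\end{equation}
The first relation is the K\"ahler identity for the two Laplacians. For the second, $\|\beta\|^2$ is a constant times $\int\omega_\delta\wedge\beta\wedge\bar\beta$. By Stokes' theorem and the gradient bound, this is at most $C\|\beta\|\|d\beta\|$. For the third, $\beta_t=h^t\beta$ is defined locally up to a constant factor of modulus one. So $\beta_t\wedge d\bar\beta_t$ is single valued, and $\int d\beta_t\wedge d\bar\beta_t=0$. Comparing types gives $\|\partial\beta_t\|\le\|\db\beta_t\|\le\|\db\beta\|$, and we expand $\partial\beta_t$.

By completeness, test forms are dense in $\operatorname{Dom}\partial\cap\operatorname{Dom}\partial^*$ in the graph norm, so \eqref{three} holds on this space. In particular $\partial:L^2_{n-1,0}\to L^2_{n,0}$ has closed range. A form orthogonal to the range is holomorphic on $D'$. Being square integrable, it extends across $Z$ and lies in $A^2(D)$. Thus $u$ is in the range.

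The solution of $\partial\gamma_\delta=u$ of least norm has $\partial^*\gamma_\delta=0$, and so it satisfies \eqref{gamma} in the metric $\omega_\delta$. As $\delta\to0$, $\omega_\delta\to\omega$ locally uniformly on $D'$. Any weak $L^2_{\rm loc}$ limit $\gamma$ of the $\gamma_\delta$ has the required properties.

\emph{Step 4: integration by parts.} We claim that
\begin{equation}\label{stokes}
\int_{D'}\alpha\wedge d\bar\gamma=0.
\end{equation}
This needs proof because $\omega$ is incomplete at $Z$. Put $H=(h\circ k)\bar h$. By \eqref{lift}, $|H-|h|^2|\le|h|^2/2$. So the principal power $H^\nu$ is defined, and $|H^\nu|\le C|h|^{2\Re\nu}$ locally uniformly in $\nu$. By \eqref{qc} and \eqref{gamma}, the function
\[
J(\nu)=\int_{D'}H^\nu\,\alpha\wedge\Big(d\bar\gamma+\nu\,\frac{d\bar h}{\bar h}\wedge\bar\gamma\Big)
\]
is holomorphic for $\Re\nu>0$. Since $d(h\circ k)\wedge\alpha=k^*(dh\wedge g)=0$, the integrand is $(-1)^nd(H^\nu\alpha\wedge\bar\gamma)$.

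Take a smooth $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The functions $\chi_j=\chi(\varphi/j)(1-\chi(j|h|))$ have compact support in $D'$ and tend to $1$. They satisfy $|h|^2|d\chi_j|_\omega\le C/j$. Since $|\alpha|_\omega|\gamma|_\omega$ is integrable, Stokes' theorem gives $J(\nu)=0$ for real $\nu\ge1$. Hence $J\equiv0$.

Now let $\nu\downarrow0$. The forms $\nu H^\nu\bar h^{-1}d\bar h\wedge\bar\gamma$ are bounded in $L^2$, by \eqref{gamma} with $t=2\nu$. They tend to zero in $L^2_{\rm loc}(D')$, and hence weakly in $L^2$. The other term converges by dominated convergence. This proves \eqref{stokes}.

\emph{Step 5.} Separating types in \eqref{stokes} gives
\[
\|u\|^2=\Big|\int\alpha^{n,0}\wedge\overline{\partial\gamma}\Big|
=\Big|\int\alpha^{n-1,1}\wedge\overline{\db\gamma}\Big|\le\|\alpha^{n-1,1}\|_\omega\|u\|.
\]
That is,
\begin{equation}\label{beur}
\|\alpha^{n,0}-\Pi_D\alpha^{n,0}\|\le\|\alpha^{n-1,1}\|_\omega .
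\end{equation}
Together with \eqref{qc}, this proves the proposition.
\end{proof}

\section{The localization and its polar maps}

\begin{definition}
A \emph{localization in $B$} is a family of deformations $r_s$, $0\le s\le s_0$, with $s_0>0$, together with lifts $k_s$ of $\kappa_s=\kappa_{r_s}$, such that:
\begin{enumerate}
\item[(i)] $r_0=\rho$ and $\|r_s-r_{s'}\|_{1,1}\le C|s-s'|$;
\item[(ii)] $r_s$ is nonincreasing in $s$, and $r_s(a)=-s$;
\item[(iii)] $k_0=\id$, and $k_s(x)$ is locally Lipschitz in $(x,s)$.
\end{enumerate}
\end{definition}

Write $D_s$ and $D_s^*$ for the corresponding sets in Proposition \ref{apriori}. The sets $D_s$ increase with $s$, and they contain $p$ when $s>0$. The sets $D_s^*$ move the other way.

\begin{lemma}\label{mono}
For every localization with $s_0$ small, $D_s^*\subset D_0$.
\end{lemma}

\begin{proof}
Put $R(q,s)=r_s(q)$ and $\dot r=\partial r_s/\partial s\le0$. By \eqref{polar}, almost everywhere in $(q,s)$,
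\[
dR=\rho_1\,dq+\rho_2\,d\bar\kappa,\qquad dR=2\Re(\lambda\rho_1\,dq)+\dot r\,ds.
\]
Eliminating $\rho_1\,dq$ gives
\[
(2\Re\lambda-1)\,dR=2\Re(\lambda\rho_2\,d\bar\kappa)-\dot r\,ds.
\]
So in the bi-Lipschitz coordinates $(\kappa_s(q),s)$ the function $R$ is nondecreasing in $s$. This means that $\rho(\kappa_s(q))\le r_s(q)$.
\end{proof}

\subsection{The unramified case}
Suppose first that $F$ is the identity. We may drop the extra coordinate and take $h$ constant. If $G\ge0$ is any test function in $B$ with $G(a)=1$, then
\[
r_s=\rho-sG,\qquad k_s=\kappa_s
\]
is a localization. Nothing more is needed at a strictly pseudoconvex point.

To see what changes when $F$ ramifies, let $v=V_rG$ be the derivative of $\kappa_{r+sG}$ at $s=0$. It is determined, along with a scalar function $b$, by
\begin{equation}\label{lin}
\rho_2\bar v=G,\qquad b\rho_1+\lambda\rho_{12}\bar v=\partial G,
\end{equation}
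where the derivatives of $\rho$ are taken at $(q,\overline{\kappa_r(q)})$. Thus $V_rG(q)$ is a real linear function of $(G(q),dG(q))$, with uniformly Lipschitz coefficients. If the polar maps are to have lifts, this velocity must be tangent to $Y$ and to the branch locus. This is a condition of Neumann type on $G$ along a singular set.

\subsection{The ramified case}
Let $Y_h=\{(\hat q,h(\hat q)):\hat q\in Y\}\subset\C^{N+1}$, and put $A=Y\cup Y_h$. The second sheet will give the inequality in \eqref{lift}.

Consider a filtration $A=A^n\supset\dots\supset A^0\supset A^{-1}=\emptyset$ by complex analytic sets, such that each $S^j=A^j\setminus A^{j-1}$ is empty or a $j$-dimensional complex manifold. For $q\in S^j$ put
\[
T_q=T_qS^j,\qquad d_j(q)=\min\big(1,\dist(q,A^{j-1})\big).
\]
Let $P_q$ and $Q_q$ be the orthogonal projections onto $T_q$ and $T_q^\perp$. A vector field $v$ is \emph{stratified} if $Qv=0$ at all points of $A$ where it is defined. We use two known theorems.

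\smallskip
\noindent\textbf{Lipschitz stratification} (Mostowski \cite{M}, in the form of \cite[Prop.~1.5]{P}; see also \cite[\S2.2]{PP}). \emph{Near $F(p_0)$ there is such a filtration with the following property. If $A^{j-1}\subset E\subset A^j$, every stratified Lipschitz field $v$ on $E$ has a stratified extension $v'$ to $A^j$ with $\|v'\|_{0,1}\le C\|v\|_{0,1}$.}

\smallskip
\noindent\textbf{Quasiconvex decomposition} (Kurdyka \cite{Ku}). \emph{A bounded subanalytic subset of Euclidean space is a finite union of sets $\Sigma$ in which any two points $q,q'$ are joined by an arc in $\Sigma$ of length at most $C|q-q'|$.}

\smallskip
We call such sets $\Sigma$ \emph{quasiconvex}. Call a bounded matrix function $M$ on $S^j$ a \emph{multiplier} if
\[
|M(q)-M(q')|\le C|q-q'|/d_j(q).
\]
Bounded Lipschitz functions are multipliers. So are sums and products of multipliers, and their inverses when these are bounded. If $v$ is Lipschitz on $A^j$ and vanishes on $A^{j-1}$, then $|v|\le\|v\|_{0,1}d_j$. Hence $Mv$, extended by zero to $A^{j-1}$, is Lipschitz with norm at most $C\|v\|_{0,1}$.

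Only the following three properties of the filtration, near $a$, will be needed.
\begin{enumerate}
\item[(S1)] $|Q_qP_a|\to0$ as $q\to a$ in $A$.
\item[(S2)] $Q$ is a multiplier on each $S^j$.
\item[(S3)] If $v$ is a Lipschitz field on $\C^{N+1}$, supported near $a$, with $Qv=0$ on $A^{j-1}$, then $Qv$ is Lipschitz on $A^j$ with norm at most $C\|v\|_{0,1}$.
\end{enumerate}
For (S1), extend a vector of $T_a$ to a stratified Lipschitz field on $A$. For (S2), take a unit vector $\xi\in T_q$ and extend the field equal to $d_j(q)\xi$ at $q$ and to $0$ on $A^{j-1}$. This gives $|Q_{q'}\xi|\le C|q-q'|/d_j(q)$, which suffices because $T_q$ and $T_{q'}$ have the same dimension. For (S3), write $Qv=Q(v-v')$, where $v'$ is a stratified extension of $v|_{A^{j-1}}$.

We can now define the partition in Theorem \ref{thm2}. Shrink $U$ to the preimage of a small ball about $F(p_0)$, and split each $S^j\cap Y$ into complex manifolds by taking successive singular sets. Hypothesis (a) then implies
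\begin{equation}\label{trans}
d\rho(a)|_{T_a}\ne0.
\end{equation}
Under hypothesis (b), we choose $h$ and the filtration for the germ $f$, and take products with the $w$-axis. Properties (S1) and (S2) persist. So does (S3), as one sees by varying $w$ and the remaining variables separately. Since $T_a$ contains the $w$-axis, \eqref{trans} holds again.

\begin{proposition}\label{exist}
Assume \textup{(S1)--(S3)} and \eqref{trans}. Then there is a localization in every sufficiently small ball $B$.
\end{proposition}

Call a homeomorphism of $\C^{N+1}$ \emph{admissible} if it is the identity outside $B$ and maps each of $Y\cap B$, $Y_h\cap B$ and $A^j\cap B$ onto itself.

The flow of a stratified Lipschitz field vanishing outside $B$ is admissible. Indeed, by uniqueness for ordinary differential equations, a trajectory through a point of $S^j$ remains in $S^j$ for nearby times. As $A$ is closed, it remains in one component of $S^j$ for all time. Finally, $Y$ and $Y_h$ are closures of unions of components of $S^n$.

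We first solve the linearized problem. In the next lemma $\kappa$ need not be the polar map of $r$.

\begin{lemma}\label{linear}
There is $\eps_0\in(0,1/2)$ such that, for every sufficiently small $B$, there is a constant $C_B$ with the following property. Let $r$ be a deformation of size $\eps_0$, and let $\kappa$ be admissible with $\|\kappa-\id\|_{0,1}\le\eps_0$. Then there is $G\ge0$, vanishing outside $B$, with $G(a)=1$, $\|G\|_{1,1}\le C_B$, and
\begin{equation}\label{neumann}
V_rG(q)\in T_{\kappa(q)}\qquad(q\in A).
\end{equation}
\end{lemma}

\begin{proof}
All constants below are independent of $r$ and $\kappa$. Put $Q'_q=Q_{\kappa(q)}$. Since $d_j\circ\kappa\asymp d_j$, the function $Q'$ is a multiplier. Apply $\kappa$ to secants of $S^j$ at $q$ and pass to a limit. This shows that each unit vector of $T_q$ lies within $\eps_0$ of $T_{\kappa(q)}$. Hence $|Q'-Q|\le\eps_0$.

\emph{Step 1: correction at one point.} Let $R_q\eta$ be the value of $V_rG(q)$ when $G(q)=0$ and $\nabla G(q)=\eta$. Consider the real linear map
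\[
M=QQ'RQ+P.
\]
We claim that $M$ has a uniformly bounded inverse on $A\cap B_1$, if $\eps_0$ and the ball $B_1$ are small.

By (S1) and \eqref{trans}, the spaces $T_q$, for $q$ near $a$, lie in a compact family of complex subspaces $T$ on which $\rho_1(a,\bar a)\neq0$. By continuity it suffices to treat such a $T$, with $Q'=Q$ and with the coefficients of \eqref{lin} frozen at $(a,\bar a)$ and $\lambda=1$. Suppose that $\eta\in T^\perp$ and $v=R\eta\in T$. The covector $\partial G$ corresponding to $\eta$ vanishes on $T$. So \eqref{levi} gives $v=0$ and $b=0$, and then $\eta=0$ by \eqref{lin}. This proves the claim.

Given any vector $v$, put
\begin{equation}\label{eta}
\eta=-M^{-1}Q\,Q'v .
\end{equation}
Then $\eta\in T_q^\perp$ and $QQ'(v+R\eta)=0$. As $Q$ is injective on the range of $Q'$, it follows that
\begin{equation}\label{fix}
Q'(v+R\eta)=0.
\end{equation}
We also take $B_1$ so small that it misses $A^{j-1}$, where $a\in S^j$, and we assume $B\subset B_1$.

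\emph{Step 2: a solution without the sign condition.} Let $B'\subset B_1$ be a ball. We find a solution of \eqref{neumann} which vanishes outside $B'$, equals $1$ at $a$, and has $C^{1,1}$ norm bounded in terms of $B'$ only.

Cover $A\cap B'$ by finitely many quasiconvex sets $\Sigma_1=\{a\},\Sigma_2,\dots$. Each is contained in some $S^j\cap B'$, and they are ordered by nondecreasing $j$. Put
\[
E_i=(\C^{N+1}\setminus B')\cup\Sigma_1\cup\dots\cup\Sigma_i .
\]
Start with a test function $G$ in $B'$ with $G(a)=1$. Suppose inductively that $G$ vanishes outside $B'$ and satisfies \eqref{neumann} on $A\cap E_{i-1}$. Let $\Sigma_i\subset S^j$, so that $A^{j-1}\subset E_{i-1}$ and $E_i\cap B'\subset A^j$.

Put $v=V_rG$. Property (S3), applied to $v\circ\kappa^{-1}$, shows that $Q'v$ is Lipschitz on $A^j$. It vanishes on $A^j\cap E_{i-1}$, and $v$ itself vanishes outside $B'$. Define $\eta$ on $\Sigma_i$ by \eqref{eta}. Since $M^{-1}Q$ is a multiplier, $\eta$ is Lipschitz on $\Sigma_i$, and
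\[
|\eta(q)|\le C\dist(q,E_{i-1}).
\]
Extended by zero, $\eta$ is therefore Lipschitz on $E_i$. We claim that, for the real inner product,
\begin{equation}\label{whitney}
|\langle\eta(q),q'-q\rangle|\le C|q'-q|^2\qquad(q,q'\in E_i).
\end{equation}
If one of the points lies in $E_{i-1}$, then $|\eta(q)|\le C|q'-q|$ and the claim is clear. Otherwise join them by an arc $c(t)$ in $\Sigma_i$ of length at most $C|q'-q|$, parametrized by arc length. The field $\eta$ is normal to $S^j$, so
\[
\langle\eta(q),q'-q\rangle=\int\langle\eta(q)-\eta(c(t)),\dot c(t)\rangle\,dt,
\]
and \eqref{whitney} follows.

By Whitney's theorem \cite[Ch.~VI, Thm.~4]{St}, applied on $\overline{E_i}$, there is $G'$ with $\|G'\|_{1,1}\le C$ such that $G'=0$ and $\nabla G'=\eta$ on $E_i$. Adding $G'$ to $G$ changes neither $G(a)$ nor the $1$-jet of $G$ on $E_{i-1}$. By \eqref{fix}, the sum satisfies \eqref{neumann} on $A\cap E_i$. This completes the induction.

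\emph{Step 3: the sign.} Let $G_0$ be the solution for $B'=B_1$. Its bound does not depend on $B$, so $G_0\ge1/2$ on $2B$ once $B$ is small. Let $G_1$ be the solution for $B'=B$. Put $G=G_1^2/G_0$ on $B$ and $G=0$ elsewhere. At each point, the $1$-jet of $G$ is a real linear combination of those of $G_0$ and $G_1$. So $G$ satisfies \eqref{neumann}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
We use Euler's method with step $\delta$, starting from $(r^0,\kappa^0)=(\rho,\id)$. Given $(r^i,\kappa^i)$, take $G^i$ from Lemma \ref{linear} and put $v^i=V_{r^i}G^i$. The field $v^i\circ(\kappa^i)^{-1}$ is stratified and Lipschitz, and it vanishes outside $B$. Let $\tau^i$ be its flow at time $-\delta$, and set
\[
r^{i+1}=r^i-\delta G^i,\qquad \kappa^{i+1}=\tau^i\circ\kappa^i .
\]
Then $\kappa^{i+1}$ is admissible, and
\[
\|r^{i+1}-r^i\|_{1,1}+\|\kappa^{i+1}-\kappa^i\|_{0,1}\le C\delta .
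\]
So the construction continues as long as $i\delta\le s_0$, for some $s_0>0$ independent of $\delta$. In the supremum norm,
\[
\kappa^{i+1}=\kappa^i-\delta v^i+O(\delta^2),\qquad
\kappa_{r^{i+1}}=\kappa_{r^i}-\delta v^i+O(\delta^2).
\]
Hence $\sup|\kappa^i-\kappa_{r^i}|\le C\delta$.

Interpolate the $r^i$ linearly in $s=i\delta$, and let $\delta\to0$. By the Arzel\`a--Ascoli theorem a subsequence converges in $C([0,s_0];C^1)$. The limit $r_s$ satisfies (i) and (ii). Its polar map $\kappa_s$ is a uniform limit of admissible maps which are uniformly bi-Lipschitz, so it is admissible.

Next let $q=(\hat q,0)\in Y\cap B$ and $q'=(\hat q,h(\hat q))$. By admissibility,
\[
\kappa_s(q)=(\hat q_1,0),\qquad \kappa_s(q')=(\hat q_2,h(\hat q_2)).
\]
Since $\operatorname{Lip}(\kappa_s-\id)\le Cs$ and $|q'-q|=|h(\hat q)|$, we get
\[
|\hat q_2-\hat q_1|+|h(\hat q_2)-h(\hat q)|\le Cs|h(\hat q)|.
\]
As $h$ is Lipschitz, it follows that $|h\circ\kappa_s-h|\le Cs|h|\le|h|/2$ on $Y$, after decreasing $s_0$.

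In particular $\kappa_s$ is an isotopy of $Y\setminus h^{-1}(0)$. Lift it through the covering \eqref{cover}, starting from the identity. The lifted isotopy preserves each component of $F^{-1}(B_0)$, so it restricts to $X\setminus Z$. It satisfies \eqref{lift} and (iii).
\end{proof}

\section{Proofs of the theorems}

Fix a localization in $B$, and an open set $V_1\subset X$ containing $X\cap F^{-1}(\overline B)$. Let $\Phi(x,\bar y)$ be bounded and holomorphic in $(x,\bar y)$ for $x,y\in V_1$. Let $\phi\in L^2(D_0)$ equal $\Phi(x,\bar x)$ on $D_0\cap V_1$. Define $\phi_s$ almost everywhere on $D_s$ by
\[
\phi_s(x)=\Phi\big(x,\overline{k_s(x)}\big)\ \text{ in }V_1,\qquad \phi_s(x)=\phi(x)\ \text{ elsewhere}.
\]

\begin{lemma}\label{invariance}
For $g_1\in A^2(D_s)$ and $g\in A^2(D_0)$,
\[
\int_{D_s}(g_1-\phi_s)\wedge\overline{k_s^*g}=\int_{D_0}(g_1-\phi)\wedge\bar g.
\]
\end{lemma}

\begin{proof}
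On the set
\[
\mathcal D=\{(x,\sigma)\in(V_1\setminus Z)\times[0,s]:x\in D_\sigma\}
\]
consider the locally Lipschitz map $\Psi(x,\sigma)=(x,\bar y)$, where $y=k_\sigma(x)$. On its image $x\in D_s\cap V_1$, and $y\in D_0\cap V_1$ by Lemma \ref{mono}. Also $\Re\, h(x)\overline{h(y)}>0$ there. Put
\[
\Theta_\nu=\Psi^*\Big[\big(h(x)\overline{h(y)}\big)^\nu\big(g_1(x)-\Phi(x,\bar y)\big)\,\overline{g(y)}\;dx\wedge d\bar y\Big].
\]
The form in brackets is holomorphic of top degree in $(x,\bar y)$, so $\Theta_\nu$ is closed. By \eqref{polar}, $R(x,\sigma)=r_\sigma(F(x))$ is the pullback of the holomorphic function $\rho(F(x),\overline{F(y)})$. Hence $dR\wedge\Theta_\nu=0$.

Let $\chi$ be as in Step 4 of Section 2. Let $\chi_0\in C_0^\infty(V_1)$ equal $1$ near $X\cap F^{-1}(\overline B)$. Apply Stokes' theorem for Lipschitz maps to
\[
\chi_0(x)\,\big(1-\chi(-jR)\big)\,\big(1-\chi(j|h(x)|)\big)\,\Theta_\nu ,
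\]
which has compact support in $\mathcal D$. The derivative of the first cutoff contributes nothing, since $k_\sigma=\id$ on its support. The derivative of the second contributes nothing, since $dR\wedge\Theta_\nu=0$.

For the third, use the metric $|dF|^2+d\sigma^2$. In this metric $dh$ and the differential of $(x,\sigma)\mapsto k_\sigma(x)$ are bounded, and each $k_\sigma$ distorts volume by a bounded factor. By the Schwarz inequality, the contribution for real $\nu\geq1$ is at most
\[
Cj^{1-2\nu}\int_0^s\|g_1-\phi_\sigma\|_{L^2(D_\sigma)}\,\|g\|\,d\sigma .
\]
This tends to zero as $j\to\infty$. So for $\nu\ge1$ the form $\chi_0\Theta_\nu$ has the same integral over the slices $\sigma=0$ and $\sigma=s$.

By \eqref{lift}, both integrals are holomorphic for $\Re\nu>0$ and continuous as $\nu\downarrow0$. Hence they agree at $\nu=0$. The parts of the two integrals in the lemma that carry the factor $1-\chi_0$ are identical.
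\end{proof}

\begin{proposition}\label{main}
Under the hypotheses of Theorem \ref{thm2}, for each bounded neighborhood $V$ of $p$ there are a neighborhood $V_2$ of $p$ and a constant $C$ with the following property. Let $u\in L^2(\Omega)$ be orthogonal to $A^2(\Omega)$. Let $\Phi(x,\bar y)$ be bounded and holomorphic in $(x,\bar y)$ for $x,y\in V$. If $g_0=\Phi(x,\bar x)-u$ is holomorphic in $\Omega\cap V$, then it extends holomorphically to $V_2$, and
\[
\sup_{V_2}|g_0|\le C(\|u\|+\sup|\Phi|).
\]
\end{proposition}

\begin{proof}
Choose $B_0$ so small that $X\subset V$ and $D_0=\Omega\cap X$. Take $\chi_1\in C_0^\infty(X)$ equal to $1$ on a neighborhood $V_1$ of $p$.

By H\"ormander's theorem, $\db$ has closed range on $L^2(\Omega)$. So $u=\db^*\beta$ with $\|\beta\|\le C\|u\|$. The function $u'=\db^*(\chi_1\beta)$ equals $u$ on $\Omega\cap V_1$, and $\|u'\|\le C\|u\|$. It is orthogonal to $A^2(D_0)$. Indeed, if $g\in A^2(D_0)$ and $\chi_2\in C_0^\infty(X)$ equals $1$ near the support of $\chi_1$, then
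\[
(u',g)=(\chi_1\beta,\db(\chi_2g))=0.
\]
Thus $\phi=u'+g_0$ equals $\Phi(x,\bar x)$ on $D_0\cap V_1$, and $\Pi_{D_0}\phi=g_0$.

Choose $B$ so small that $X\cap F^{-1}(\overline B)\subset V_1$ and Proposition \ref{exist} applies. Then fix $s>0$ so small that Proposition \ref{apriori} applies to $r_s$. The operator
\[
\mathcal T:A^2(D_s^*)\to A^2(D_s),\qquad \mathcal Tg=\Pi_{D_s}(k_s^*g)^{n,0},
\]
is bounded below by $1/2$, so its adjoint is onto. The functional $g\mapsto(\phi_s,(k_s^*g)^{n,0})$ has norm at most $2\|\phi_s\|$. Hence there is $g_1\in A^2(D_s)$, with $\|g_1\|\le4\|\phi_s\|$, such that
\[
\int_{D_s}(g_1-\phi_s)\wedge\overline{k_s^*g}=0\qquad\text{for all }g\in A^2(D_s^*).
\]
By Lemma \ref{mono}, this applies to every $g\in A^2(D_0)$. Lemma \ref{invariance} now shows that $g_1-\phi$ is orthogonal to $A^2(D_0)$. So $g_1=g_0$ on $D_0$.

The open set $D_s$ contains $p$, and $\|\phi_s\|\le C(\|u\|+\sup|\Phi|)$. Any neighborhood $V_2\Subset D_s$ of $p$ will therefore do.
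\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that $\db u$ is analytic at $p$. Its analytic extension is $\db$-closed near $p$, so it equals $\db[\Phi(x,\bar x)]$ for a holomorphic $\Phi$. Proposition \ref{main} shows that $u=\Phi(x,\bar x)-g_0$ is analytic at $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $p$ has finite type, then $f$ is finite at all points near $z(p)$. Apply Theorem \ref{thm2}(b) with $F=(f(z),w)$ and the strictly plurisubharmonic function $\rho(\xi,w)=\exp(|\xi|^2-\Im w)-1$.

For the converse we use the argument of Catlin \cite{Ca} and Diederich--Pflug \cite{DP}. If $p$ has infinite type, there are embedded closed analytic discs $\Delta\subset\partial\Omega$ arbitrarily close to $p$. The translates $\Delta+(0,i\delta)$ lie in $\Omega$ for small $\delta>0$. Let $x_0$ be the center of $\Delta$. We have $K(x,x)\to\infty$ as $x\to x_0$ by \cite{Pf}. By uniform boundedness, some $g\in A^2(\Omega)$ is unbounded along $x_0+(0,i\delta)$ as $\delta\downarrow0$.

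Take a cutoff $\chi$ equal to $1$ near $x_0$ and to $0$ near $\partial\Delta$, and put $u=\chi g-\Pi_\Omega(\chi g)$. Then $\db u=0$ near $x_0$ and near $\partial\Delta$. If $\Omega$ were analytically regular at these points, $u$ would be bounded near them. Then $\Pi_\Omega(\chi g)$ would be bounded near $\partial\Delta$. By the maximum principle it would be uniformly bounded on the translated discs. So $g$ would be bounded along $x_0+(0,i\delta)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take disjoint balls $V\ni p$ and $V'\ni p'$. Apply Proposition \ref{main} with $\Phi=0$ and $u=\phi-\Pi_\Omega\phi$, where $\phi\in L^2(\Omega\cap V')$. It shows that $\Pi_\Omega$ maps $L^2(\Omega\cap V')$ continuously into the bounded holomorphic functions on a fixed ball about $p$.

For $y\in\Omega\cap V'$ we have $K(\cdot,y)=\Pi_\Omega\phi_y$, where $\phi_y$ is the translate to $y$ of a radial test function of integral one and small support. So $K(\cdot,y)$ extends to that ball, and the extension depends smoothly on $y$. By the identity theorem it is antiholomorphic in $y$. This settles the case $p'\in\Omega$.

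If $p'\in\partial\Omega$, we argue in the same way at $p'$. After shrinking the balls, $K$ is holomorphic in $(x,\bar y)$ on
\[
\big(V\times(\Omega\cap V')\big)\cup\big((\Omega\cap V)\times V'\big).
\]
By the cross theorem \cite{JP}, it extends to the open set $\{\varpi(x)+\varpi'(y)<1\}$. Here $\varpi$ and $\varpi'$ are the upper regularized relative extremal functions of $\Omega\cap V$ in $V$ and of $\Omega\cap V'$ in $V'$. An open set is not thin at a smooth boundary point, so $\varpi(p)=\varpi'(p')=0$. This proves the first assertion.

For the second, cover a compact set $\{|F|^2\le c_0\}$ by finitely many neighborhoods $U$ from Theorem \ref{thm2}. The function $|F|^2$ has finitely many critical values on this compact set. The function $|q|^2$ has finitely many on each manifold of the partitions, since these are bounded and semianalytic. For every other $c<c_0$, the boundary of $\{|F|^2<c\}$ is smooth and (a) holds at each of its points.
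\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Identify $(z,t)$ with $(z,t+i|f(z)|^2)$. Let $\Omega$ be the intersection of \eqref{special} with a small ball about the given point $p$. The fields $\overline L_j$ are analytic and independent, and they commute. So near $p$ there is an analytic $\phi$ with $\overline L_j\phi=\overline L_ju$ for all $j$. The smooth CR function $g=\phi-u$ extends holomorphically to $\Omega$ near $p$, smoothly up to the boundary, because the boundary is pseudoconvex, real analytic and of finite type \cite{BF}.

Cut off the $v_j$ away from $p$, so that $u=\sum L_jv_j$ has small compact support. Extend $u$ to a function $\tilde u\in C^\infty(\overline\Omega)$ with small support, equal near $p$ to $\phi(z,\Re w)-g$. If $g'$ is holomorphic near the support of $\tilde u$, then $L_j\overline{g'}=0$ on the boundary, and so
\[
\int_\Omega\partial_w\tilde u\;\overline{g'}\,dV=\frac i2\int\sum_j(L_jv_j)\,\overline{g'}\,dV(z)\,dt=0.
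\]
Approximating by $g'(z,w+i\delta)$, we see that $\partial_w\tilde u$ is orthogonal to every $g'\in A^2(\Omega)$. By Theorem \ref{thm1}, $\partial_wg$ extends holomorphically past $p$. Integrating in $w$, so does $g$. Hence $u$ is analytic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $\Omega$ be the unit disc bundle in $\mathcal L^*$. Near a boundary point it has the form $|e^w|^2(1+|f(z)|^2)<1$ with $f$ finite, so hypothesis (b) holds.

The only global property of $\Omega$ used for Proposition \ref{main} and the first part of Theorem \ref{thm3} is that $\db$ has closed range on forms of top holomorphic degree. Here this follows from the subelliptic estimate of \cite{K79,DF78}, since $\partial\Omega$ is compact, real analytic, pseudoconvex and free of complex curves.

Expansion in the fiber variables $\xi,\eta$ shows that the Bergman kernel of $\Omega$ is a constant multiple of
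\[
\sum_{j\ge1}jK_j(x,y)(\xi\bar\eta)^{j-1}.
\]
For $x\ne y$ it extends holomorphically across $|\xi|=|\eta|=1$, locally uniformly in $(x,y)$. Cauchy's inequalities give the decay.
\end{proof}

\begin{remark}
Let $f_1,\dots,f_N$ be homogeneous polynomials of arbitrary positive degrees whose only common zero is the origin. Then no level $c>0$ is exceptional in Theorem \ref{thm3}. Indeed, if $f_1(p)\ne0$, use the coordinates $e^wx(z)$, where $x(z)$ parametrizes $\{f_1=f_1(p)\}$. Hypothesis (b) then holds for the map $(f_2(x(z)),\dots,f_N(x(z)),w)$.
\end{remark}

\begin{remark}
Our theorems concern the Bergman projection and Kohn's solution for $(0,1)$-forms. We make no claim about the $\db$-Neumann operator itself, which depends on a Hermitian metric on forms. We also make no claim at points where the transversality condition \eqref{trans} fails.
\end{remark}

\begin{thebibliography}{DT95}

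\bibitem[BF]{BF} E. Bedford and J. E. Forn\ae ss, \emph{Local extension of CR functions from weakly pseudoconvex boundaries}, Michigan Math. J. \textbf{25} (1978).

\bibitem[Ca]{Ca} D. Catlin, \emph{Necessary conditions for subellipticity and hypoellipticity for the $\db$-Neumann problem on pseudoconvex domains}, in Recent Developments in Several Complex Variables, Ann. of Math. Stud. \textbf{100}, 1981.

\bibitem[Ch]{Ch} Y.-L. Chiang, \emph{Bergman kernel asymptotics for semipositive line bundles near curvature-degenerate points}, arXiv:2609.24869.

\bibitem[CG]{CG} M. Christ and D. Geller, \emph{Counterexamples to analytic hypoellipticity for domains of finite type}, Ann. of Math. \textbf{135} (1992).

\bibitem[DT88]{DT88} M. Derridj and D. S. Tartakoff, \emph{Local analyticity for $\Box_b$ and the $\db$-Neumann problem at certain weakly pseudoconvex points}, Comm. Partial Differential Equations \textbf{13} (1988).

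\bibitem[DT91]{DT91} M. Derridj and D. S. Tartakoff, \emph{Local analyticity for the $\db$-Neumann problem and $\Box_b$: some model domains without maximal estimates}, Duke Math. J. \textbf{64} (1991).

\bibitem[DT93]{DT93} M. Derridj and D. S. Tartakoff, \emph{Analyticit\'e microlocale pour $\Box_b$ dans des domaines pseudoconvexes d\'ecoupl\'es}, Ast\'erisque \textbf{217} (1993), 75--83.

\bibitem[DT95]{DT95} M. Derridj and D. S. Tartakoff, \emph{Microlocal analyticity for the canonical solution to $\db_b$ on some rigid weakly pseudoconvex hypersurfaces in $\C^2$}, Comm. Partial Differential Equations \textbf{20} (1995).

\bibitem[DF]{DF78} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. \textbf{107} (1978).

\bibitem[DP]{DP} K. Diederich and P. Pflug, \emph{Necessary conditions for hypoellipticity of the $\db$-problem}, in Recent Developments in Several Complex Variables, Ann. of Math. Stud. \textbf{100}, 1981.

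\bibitem[DoF]{DoF} H. Donnelly and C. Fefferman, \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. \textbf{118} (1983).

\bibitem[G]{G} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991).

\bibitem[Hu]{Hu} C. Huang, \emph{Extension of holomorphic canonical forms on complete $d$-bounded K\"ahler manifolds}, arXiv:2004.13246.

\bibitem[JP]{JP} M. Jarnicki and P. Pflug, \emph{Separately Analytic Functions}, European Mathematical Society, 2011.

\bibitem[K79]{K79} J. J. Kohn, \emph{Subellipticity of the $\db$-Neumann problem on pseudo-convex domains: sufficient conditions}, Acta Math. \textbf{142} (1979).

\bibitem[K05]{K05} J. J. Kohn, \emph{Hypoellipticity and loss of derivatives}, with an appendix by M. Derridj and D. S. Tartakoff, Ann. of Math. \textbf{162} (2005).

\bibitem[Ku]{Ku} K. Kurdyka, \emph{On a subanalytic stratification satisfying a Whitney property with exponent 1}, in Real Algebraic Geometry (Rennes, 1991), Lecture Notes in Math. \textbf{1524}, 1992.

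\bibitem[LRY]{LRY} K. Liu, S. Rao and X. Yang, \emph{Quasi-isometry and deformations of Calabi--Yau manifolds}, Invent. Math. \textbf{199} (2015).

\bibitem[M]{M} T. Mostowski, \emph{Lipschitz equisingularity}, Dissertationes Math. \textbf{243} (1985).

\bibitem[P]{P} A. Parusi\'nski, \emph{Lipschitz properties of semi-analytic sets}, Ann. Inst. Fourier \textbf{38} (1988), no.~4, 189--213.

\bibitem[PP]{PP} A. Parusi\'nski and L. P\u aunescu, \emph{Lipschitz stratification of complex hypersurfaces in codimension 2}, J. Eur. Math. Soc. \textbf{25} (2023), 1743--1781.

\bibitem[Pf]{Pf} P. Pflug, \emph{Quadratintegrable holomorphe Funktionen und die Serre-Vermutung}, Math. Ann. \textbf{216} (1975).

\bibitem[Siu]{Siu} Y.-T. Siu, \emph{Effective termination of Kohn's algorithm for subelliptic multipliers}, Pure Appl. Math. Q. \textbf{6} (2010).

\bibitem[Sj]{Sj} J. Sj\"ostrand, \emph{Analytic wavefront sets and operators with multiple characteristics}, Hokkaido Math. J. \textbf{12} (1983).

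\bibitem[St]{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem[T78]{T78} D. S. Tartakoff, \emph{Local analytic hypoellipticity for $\Box_b$ on non-degenerate Cauchy--Riemann manifolds}, Proc. Nat. Acad. Sci. U.S.A. \textbf{75} (1978).

\bibitem[T80]{T80} D. S. Tartakoff, \emph{The local real analyticity of solutions to $\Box_b$ and the $\db$-Neumann problem}, Acta Math. \textbf{145} (1980).

\bibitem[T06]{T06} D. S. Tartakoff, \emph{Analyticity for singular sums of squares of degenerate vector fields}, Proc. Amer. Math. Soc. \textbf{134} (2006); arXiv:math/0505650.

\bibitem[Tr]{Tr78} F. Treves, \emph{Analytic hypo-ellipticity of a class of pseudodifferential operators with double characteristics and applications to the $\db$-Neumann problem}, Comm. Partial Differential Equations \textbf{3} (1978).

\end{thebibliography}
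\end{document}
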